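\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\R}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\wt}{\widetilde}

\title{O-minimality of parametric transition maps of planar vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an o-minimal expansion of the real field in which the solutions of every globally subanalytic family of scalar first-order differential equations are definable, jointly in the initial condition and the parameters. This proves Speissegger's o-minimality conjecture for parametric transition maps. It follows that, in an analytic family of vector fields on the sphere with compact base, the number and the multiplicities of limit cycles are bounded, and the parameters with a given number of limit cycles form a definable set.
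\end{abstract}

\maketitle

\section{Introduction}

Ilyashenko's analysis \cite{I} of hyperbolic polycycles rests on a quasianalytic class of germs containing the transition maps of hyperbolic saddles. Speissegger \cite{S1} embeds this class in a Hardy field of germs with iterated asymptotic expansions; see \cite{GKS} for a further extension. That construction is the first step of a programme. One wants to define transition maps, as functions of the initial point \emph{and of the parameters of the vector field}, in an o-minimal structure, and then to bound limit cycles by uniform finiteness.

The goal is stated in \cite{S2} as the \textbf{o-minimality conjecture}: the parametric transition maps of all limit periodic sets of polynomial planar vector fields generate an o-minimal structure. Kaiser, Rolin and Speissegger \cite{KRS} prove this for non-resonant hyperbolic singularities with fixed linear parts. In general, singular points split, ratios of eigenvalues become unbounded and curves of singular points appear, so that no single asymptotic scale is available.

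We prove the conjecture, for analytic as well as polynomial families. Throughout, ``subanalytic'' means globally subanalytic.

\begin{df}
A \textbf{family of equations} is a subanalytic function $f$ on a set $U\subseteq\RR^2\times\RR^m$ such that each fibre $U_\mu$ is open and each $f(\cdot,\mu)$ is $C^1$. Its \textbf{flow} is the set of all $(x_0,y_0,x_1,y_1,\mu)$ such that the graph of a solution of $dy/dx=f(x,y,\mu)$ joins $(x_0,y_0)$ to $(x_1,y_1)$ in $U_\mu$.

A \textbf{family of vector fields} $\xi_\mu$ is defined in the same way, with values in $\RR^2$. Given a subanalytic family of closed topological discs $D_\mu\subseteq U_\mu$, its \textbf{transition relation} is the set of all $(p,q,\mu)$ such that $p,q\in\partial D_\mu$ and an orbit of $\xi_\mu$ runs from $p$ to $q$ through the interior of $D_\mu$.
\end{df}

No assumption is made on the singular points. The parametric transition maps of \cite{S2} are obtained by choosing discs that have the two transversals on their boundary.

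\begin{thm}\label{main}
There is an o-minimal expansion $\R$ of $\RR_{\mathrm{an},\exp}$ with the following properties.
\begin{enumerate}
\item The flow of every family of equations is definable in $\R$.
\item For every family of vector fields, the transition relations are definable in $\R$, and so is the relation ``$p$ and $q$ lie on the same periodic orbit of $\xi_\mu$''.
\end{enumerate}
\end{thm}

\begin{cor}\label{maincor}
Let $\xi_\mu$ be a family of vector fields, or an analytic family of vector fields on the sphere over a compact subanalytic base.
\begin{enumerate}
\item The number of limit cycles of $\xi_\mu$ is bounded independently of $\mu$.
\item For each $k$, the set of all $\mu$ for which $\xi_\mu$ has exactly $k$ limit cycles is definable in $\R$. In particular, it has finitely many connected components.
\item If every $\xi_\mu$ is analytic, the multiplicities of the limit cycles are bounded independently of $\mu$.
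\end{enumerate}
\end{cor}

For analytic families, (1) is Roussarie's finite cyclicity conjecture \cite{R}. For one vector field it is Dulac's problem \cite{E,I}; see \cite{Y} for an objection to the argument of \cite{I}. Near hyperbolic polycycles, (1) and (3) are the subject of Mourtada's preprint \cite{M}. For polynomial vector fields, (1) is the main theorem of the recent OpenAI preprint \cite{O}, which Gulkanov \cite{Gu} applies to generic smooth families. These results bound the number of cycles at each parameter value. Theorem \ref{main} also controls their dependence on the parameters.

We use no result of these works, but the plan of the proof is that of \cite{O}. We take from there the flags of free and dependent scales, the trees of lateral expansions (and their name, packets), the precision $y/\Lambda$, the passage from isolated zeros to uniform bounds, and the reduction to models by subanalytic preparation. Such expansions go back to Ilyashenko's superexact expansions and his Phragm\'en--Lindel\"of theorem for cochains. Our elimination adapts the weighted blowings-up of \cite{ATW,McQ}, and our expansions of the models use the Ramis--Sibuya argument.

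Section \ref{flags} describes the complex domains and Section \ref{packets} the expansions. Section \ref{qa} proves quasianalyticity, Section \ref{implicit} closure under implicit functions, and Section \ref{elim} an elimination theorem. Section \ref{construction} constructs $\R$, Section \ref{flows} shows that it defines all flows, and Section \ref{remarks} contains some remarks. We rely on the following two facts.

\begin{fact}[{\cite[Theorem 1.9]{W}}]\label{wilkie}
An expansion of the real field by total $C^\infty$ functions is o-minimal if, for every term $f(x,\mu)$, the number of connected components of $\{x:f(x,\mu)=0\}$ is bounded independently of $\mu$.
\end{fact}

\begin{fact}[\cite{P,LR}]\label{prep}
Given finitely many subanalytic functions on $\RR^m\times\RR$, there is a finite partition into subanalytic cells such that, on each cell with open fibres, each function is zero or of the form
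\[a(x)|y-\theta(x)|^q\,U\big(b(x),\,c(x)|y-\theta(x)|^{1/p},\,d(x)|y-\theta(x)|^{-1/p}\big).\]
Here $a,b,c,d,\theta$ are subanalytic, $\theta$ is common to all the functions, $q$ is rational and $p$ is a positive integer. The arguments of $U$ are bounded, and $U$ is analytic and nonzero near the closure of their range.
\end{fact}

\section{Flags and their domains}\label{flags}

\subsection*{Convention} Sequences are indexed by $n$, and we pass to subsequences freely. We write $Y\ll Z$ if $Y/Z\to0$, and we call $Y$ and $Z$ \textbf{comparable} if $Y/Z$ has a finite nonzero limit. The \textbf{level} of a nonzero $a\in\RR^k$ is the index of its first nonzero entry, and $\RR^k$ is ordered lexicographically. The letters $c,C,N,\epsilon$ denote positive constants that may change.

\begin{df}
A \textbf{flag} is a list of sequences $Y_1\gg\dots\gg Y_k\gg1$, called \textbf{scales}, with the following structure. It contains scales $F_1\ll\dots\ll F_h$ and the \textbf{tower scales} $\exp_iF_b$, for $1\le i\le M$. With $T_b:=\exp_MF_b$ and $T_0:=1$, we have $\log T_{b-1}\ll\log F_b$. A scale lying in some interval $[e^{F_b},T_b]$ is \textbf{dependent}, and the others are \textbf{free}. For each dependent $Y_j$ there is $a_j\in\RR^k$ such that $\log Y_j-a_j\cdot Y$ converges.
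\end{df}

The vector $a_j$ is positive and of level greater than $j$, and $a_j>a_{j+1}$ if both are defined.

\begin{lemma}\label{insert}
\begin{enumerate}
\item Given a flag and a sequence $Z$, either $Z-a\cdot Y$ converges for some $a$, or $Z=a\cdot Y$ in a larger flag with the same towers. In the second case, all but at most one of the new relations $\log Y_j=a_j\cdot Y$ are exact.
\item Finitely many pairwise incomparable sequences tending to $+\infty$ are dependent scales of some flag.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Subtract from $Z$ its limiting multiples of $Y_1,Y_2,\dots$ in turn. What remains is convergent, or is $\pm Z_1$ with $Z_1\to+\infty$ comparable to no scale. Add $Z_1$ to the list and, if it is dependent, repeat with $\log Z_1$. Since $Z_{i+1}=O(\log Z_i)$, this chain leaves each interval $[e^{F_b},T_b]$ after finitely many steps. So it ends with a free scale or a convergent remainder.

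(2) Put two sequences in the same class if each is bounded by an iterated exponential of the other. For each class, let $F_b$ be $\log\log$ of its smallest member, plus a real constant chosen so that no tower scale is comparable to a given sequence. Take $M$ large, and expand the logarithms as in (1).
\end{proof}

We now let the scales depend on $\tau=x+i\eta$ and on \textbf{ordinary variables} $t\in\CC^l$. All functions also depend on $n$. A statement holds \textbf{eventually} if, for every $B$, it holds when $x\ge-B$ and $n+x$ is large enough. All asymptotic notation refers to this limit, and functions need only be defined eventually. The \textbf{tube} of radius $r$ is
\[\{(\tau,t):\ |\eta|<1,\ |\re t_i|<r,\ |\im t_i|\le r|\eta|\}.\]
A function is \textbf{symmetric} if it commutes with complex conjugation. The \textbf{test curves} are $t=t^0+t^1\sin(\tau-x_0)$, with $x_0$ real and $t^0,t^1$ real of size at most $r/4$. They lie in the tube of radius $r$ and cover the tube of radius $r/4$.

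We write $y_j$ for the continuation of $Y_j$, put $\ell_j:=\log y_j$ and $\ell_{k+1}:=0$, and call $\gamma_j:=\ell_j-\ell_{j+1}$ the \textbf{gaps}. Free scales and tower scales are \textbf{rigid}: they are entire functions of $\tau$ alone, equal to $Y_j$ at $\tau=0$, and defined as follows. Tower scales keep their defining relations. A free scale with $T_{b-1}\ll Y_j\le F_b$ (without upper bound if $b=h+1$) is given by $\ell_j=\log T_{b-1}(\tau)+ue^\tau$, for a suitable sequence $u$.

The free scales between $F:=F_b$ and $e^F$ are inserted one at a time, starting from the gap $F-\log F$. A new scale splits a gap into two parts. Let $u$ be the smaller part at $\tau=0$, and let $\theta:=\lim\log u/\log F(0)$. Continue this part as $ue^\tau$ if $\theta=0$, and as $qF^\theta$, with $q$ independent of $\tau$, otherwise. The other part is what remains. Since $\log F(x)\ge(1-o(1))e^x\log F(0)$, we have $ue^x=F^{o(1)}$ and $q=F^{o(1)}$, respectively. By induction, each such gap is either $ue^\tau$, or a finite combination of terms $ue^\tau$, $\log F$ and $qF^\theta$ in which one term $qF^\theta$ dominates, in value and in derivative. Inserting scales never changes the rigid scales already defined.

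\begin{df}
A \textbf{frame} on a flag consists of bounded symmetric $C^1$ functions $\wt\varphi_j$ with bounded gradient on some tube, one for each dependent scale and equal to zero for tower scales. The dependent scales are then defined by $\ell_j=a_j\cdot y+\wt\varphi_j$.
\end{df}

In the next lemma, $'$ is the derivative along a test curve at the real point $x$, and $\Lambda_j:=\ell_j'$, $\Lambda_{k+1}:=1$.

\begin{lemma}\label{geom}
The following hold uniformly on test curves.
\begin{enumerate}
\item $\gamma_j\to+\infty$ and $\gamma_j\lesssim\gamma_j'\lesssim\min(\gamma_j\Lambda_{j+1},\gamma_j^2)$. Hence $\ell_j\lesssim\Lambda_j\lesssim\ell_j^2$. Up to a factor $1+o(1)$, these derivatives depend only on the point and not on the curve.
\item If $|\tau-x|\lesssim1/\Lambda_j$, then $\gamma_i(\tau)-\gamma_i(x)\sim\gamma_i'(x)(\tau-x)$ for $i\ge j$.
\item If $x<\tilde x$, then $|\log(\gamma_j'(\tilde x)/\gamma_j'(x))|\lesssim1+\log(\gamma_j(\tilde x)/\gamma_j(x))$.
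\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on $j$. All is clear for a gap $ue^\tau$. Every other gap has a dominant term $qy_i^\theta$, with $i>j$, $\theta>0$ and $\log q=o(\ell_i)$; between two dependent scales, this is because $\gamma_j=(a_j-a_{j+1})\cdot y+\wt\varphi_j-\wt\varphi_{j+1}$. The other terms have smaller derivatives, so $\gamma_j'\sim\theta\gamma_j\Lambda_i$. This gives (1), as $\Lambda_i\lesssim\ell_i^2\ll\gamma_j$.

If $|\tau-x|\lesssim1/\gamma_j'$, then $|\tau-x|\Lambda_i\to0$, so (2) follows by expanding each term to first order. For (3), note that $\Lambda_i$ is the sum of the $\gamma_m'$ with $m\ge i$. So the increment of $\log\Lambda_i$ is at most a constant times one plus the increment of $\ell_i$.
\end{proof}

At a complex point, $\Lambda_j$, $\gamma_j'$ and $V_j:=y_j/\Lambda_j$ are evaluated at $(x,\re t)$. Choose $\omega(\tau)=\omega_n+\tau$, with $\omega_n\to+\infty$ so slowly that $\omega\le\gamma_j/2$ eventually on the real locus, for every $j$. For $|\eta|\le2/\Lambda_j$, put
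\[\theta_j:=\im\ell_j,\qquad\nu_j:=\frac{\pi/2-|\theta_j|}{|\eta|}.\]
For $K\ge1$, let
\[D_j(K):=\{\nu_j\ge Ke^{-\re\omega}\},\qquad I_j(K):=\{\nu_j\ge1/K\}.\]
Thus $D_j$ is almost the half-plane $\re y_j>0$, and $I_j$ is slightly smaller. In the half $\eta\ge0$ we define the \textbf{bands} and \textbf{sectors}
\[B_j(K):=D_j(K)\setminus I_j(K),\qquad S_j(K):=D_j(K)\setminus I_{j-1}(K),\]
where $I_0$ is empty and $D_{k+1}$, $I_{k+1}$ are the whole tube. The sets $D_j$, $B_j$, $S_j$ shrink as $K$ grows, and ``on $B_j$'' means ``on $B_j(K)$ for some $K$''. Finally, we put $E_1:=\re y_1$, $E_{k+1}:=0$ and
\[E_j:=\re y_j+|y_j|^{1/4}\log(1/|\eta|)\qquad(1<j\le k).\]
We put $P_j:=|y_{j-1}|/\Lambda_{j-1}$ if $y_{j-1}$ and $y_j$ are both dependent, and $P_j:=\infty$ otherwise. On $S_j$, the quantity $E_j$ will measure growth and $P_j$ the failure of holomorphy.

\begin{lemma}\label{zones}
\begin{enumerate}
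\item On $D_j$, for $i\ge j$, we have $|y_i|\sim y_i(x)$, $\theta_i\sim\eta\Lambda_i$ and $\re y_i\ge|y_i|^{1/3}$. If $i<k$, also $\nu_{i+1}-\nu_i\sim\gamma_i'$ and $\re y_{i+1}=o(\re y_i)$. In particular, $D_j\subseteq I_{j+1}(1)$.
\item On $B_j$ we have $E_j\asymp\re y_j\asymp\nu_jV_j$ and $E_{j+1}=o(\re y_j)$.
\item If $|\eta|\lesssim1/\Lambda_j$, then $\re y_{j+1}+V_{j+1}\lesssim\gamma_j'e^{-\gamma_j(x)}(\re^+y_j+V_j)$ on $D_{j+1}$, and $P_{j+1}\gtrsim V_j$.
\item On $S_{j+1}$ we have $E_{j+1}+V_{j+1}=o(P_{j+1})$. If $a_j$ and $a_{j+1}$ are defined and have different levels, then $P_{j+1}$ exceeds every power of $|y_{j+1}|\Lambda_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertions on $|y_i|$, $\theta_i$ and $\nu_i$ follow from Lemma \ref{geom}(2). Where $\pi/4\le|\theta_j|\le\pi/2$, we have $|\eta|\asymp1/\Lambda_j$ and $\re y_j\asymp\nu_jV_j$. As $\nu_j\ge e^{-\gamma_j/2}$, this gives $\re y_j\ge|y_j|^{1/3}$. Next,
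\[\pi/2-|\theta_{j+1}|=|\eta|\big(\nu_j+(1+o(1))\gamma_j'\big).\]
This yields (3), and also $\re y_{j+1}/\re y_j\lesssim e^{-\gamma_j}(1+\gamma_j'e^{\omega})\to0$. Parts (1) and (2) follow.

In (4), if $a_j$ and $a_{j+1}$ have the same level, then $\Lambda_j\asymp\Lambda_{j+1}$ and (3) applies. Otherwise let $i$ be the level of $a_j$. Then $\re\ell_j\asymp\re y_i$, while $\re\ell_{j+1}$ and $\log\Lambda_j$ are $o(\re y_i)$.
\end{proof}

\section{Lateral asymptotic expansions}\label{packets}

A function on one sector will be expanded in the band at its outer edge, with coefficients that live on the next sector. The functions defining the scales will themselves be of this kind. So we suppose given a frame and, on each $S_j$, a tuple $\varphi^{(j)}$. For $i\ge j$, we write $y_i^{(j)}$ for the scale computed from $\varphi^{(j)}$ in place of $\wt\varphi$.

\begin{df}\label{packet}
Fix $r>0$. A \textbf{$(k+1)$-packet} is a holomorphic function of $t$ on the polydisc of radius $2r$. For $j\le k$, a \textbf{$j$-packet} is a smooth function $f$ on $S_j$, together with $(j+1)$-packets $f_a$. The \textbf{exponents} $a$ range over a set of reals that is finite below every bound. We require, on every tube of radius less than $r$:
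\begin{enumerate}
\item[(i)] each derivative of $f$ is $O(e^{NE_j})$ on $S_j$, for some $N$;
\item[(ii)] each derivative of $\db f$ is $O(e^{-cP_j})$ on $S_j$, for some $c$;
\item[(iii)] for every $N$, we have $f-\sum_{a\le N}f_a\exp(-ay_j^{(j)})=O(e^{-N\re y_j})$ on $B_j$.
\end{enumerate}
Derivatives include order zero and are taken in all of $\tau$, $t$ and their conjugates. The constant $K$ may depend on the estimate, but $r$ may not. A \textbf{packet} is a $1$-packet, for some $r$, that is real on the real locus. It is holomorphic, and we extend it by symmetry.
\end{df}

Iterating (iii) attaches a tree to $f$, with functions $c_a(t)$ at its ends. We call $f$ \textbf{null} if all of these vanish. A $(k+1)$-packet is its own \textbf{limit}. A $j$-packet $f$ has limit $c(t)$ if $f-c\to0$ on $S_j$, its exponents are nonnegative, and $f_0$ has limit $c$. In that case $f^{(j)}:=f$, $f^{(j+1)}:=f_0,\ \dots,\ f^{(k+1)}=c$ are its \textbf{versions}.

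\begin{df}
A \textbf{chart} is a frame together with tuples $\varphi^{(j)}$, $1\le j\le k+1$, that are the versions of a tuple of packets with limits and vanish at tower scales. We require $\wt\varphi=\varphi^{(j)}$ on $S_j\cap I_j(1)$ and, for $j\le k$, $\wt\varphi-\varphi^{(j)}=O(e^{-\epsilon\re y_j})$ on $S_j$. A \textbf{monomial} is a function $e^{-a\cdot y}$; it is \textbf{small} if $a>0$.
\end{df}

\begin{lemma}\label{algebra}
In a chart, the following hold.
\begin{enumerate}
\item The $j$-packets form an algebra. It contains $\exp(ay_i^{(j)})$ for $i\ge j$, and $y_i^{(j)}$ for dependent $i\ge j$. Small monomials have limit $0$.
\item If $f$ is a tuple of $j$-packets with limit $c$ and $\Phi$ is holomorphic at $c(0)$, then $\Phi(f)$ is a $j$-packet with limit $\Phi(c)$.
\item The expansions \textup{(iii)} can be differentiated. The $j$-packets are closed under $\partial/\partial t_i$. If $f$ has nonnegative exponents, so does $\partial f/\partial t_i$, with constant term $\partial f_0/\partial t_i$.
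\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on $j$. Sums and products are covered by Lemma \ref{zones}(2,4). If $f$ has nonnegative exponents, then $f-f_0=O(e^{-\epsilon\re y_j})$ on $B_j$, and Taylor's formula at $f_0$ gives (2). The rest of (1) follows by downward induction on $i$: a dependent $y_i^{(j)}$ is a product of exponentials of later scales and of $\varphi_i^{(j)}$, and for $i>j$ we expand $\exp(ay_i^{(j)})$ at $y_i^{(j+1)}$. Derivatives of a rigid scale are bounded by powers of that scale, by Cauchy's formula.

For (3), any fixed derivative of the remainder in (iii) is $O(e^{C\re y_j})$ with $C$ independent of $N$. Balls of radius $e^{-\epsilon\re y_j}$ centred in a band stay in a slightly larger band. So, by interpolation, the derivatives of the remainder are $O(e^{-N'\re y_j})$ with $N'\to\infty$ as $N\to\infty$.

Apply this to $\varphi^{(j)}$. The derivatives of $y_i^{(j)}$, $i\ge j$, are combinations of those of $\varphi^{(j)}$ with coefficients $e^{o(\re y_j)}$. Hence the vector $v$ of derivatives of $\varphi^{(j)}$ of a given order satisfies $v=v_0+Av+O(e^{-N\re y_j})$. Here $A=O(e^{-\epsilon\re y_j})$, and $v_0=e^{o(\re y_j)}$ by induction on the order. So all derivatives of $\varphi^{(j)}$ and $y_i^{(j)}$ are $e^{o(\re y_j)}$ on $B_j$. For the first derivatives in $t$, the entries of $v_0$ and $A$ have expansions, those of $A$ with positive exponents. The Neumann series then gives an expansion of $v$ with nonnegative exponents, and (3) follows.
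\end{proof}

To \textbf{glue} two functions in $B_j$ means to interpolate between them by a cutoff in $\nu_j$, varying where $1/2K\le\nu_j\le1/K$ for some large $K$, and to extend by symmetry. We compute $\nu_j$ here from $\varphi^{(j+1)}$, so that the derivatives of the cutoff are $e^{o(\re y_j)}$. Where the cutoff varies, $\re y_j\asymp V_j$.

\section{Quasianalyticity}\label{qa}

\begin{thm}\label{sep}
Let $f$ be a packet. If $f$ is null, then $f=0$. Otherwise, let $a\in\RR^k$ be least with $c:=c_a\ne0$. Then $c$ is real, and the null coefficients preceding $a$ can be deleted from the expansions. After this, $fe^{a\cdot y}$ is a packet with limit $c$, all of whose versions are $c+O(e^{-\epsilon\re y_k})$.
\end{thm}

We call $ce^{-a\cdot y}$ the \textbf{leading term} of $f$. In this section all functions are restricted to a test curve. Estimates are uniform in $n$ and in the curve unless they are called \emph{qualitative}, in which case both are fixed and $x\to+\infty$.

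If $h$ is bounded and $C^1$ on a closed region $\Omega$ in the strip $|\eta|\le1$, then
\begin{equation}\label{max}
|h(\tau_0)|\le C\sup_{\partial\Omega}\big|he^{-(\tau-\tau_0)^2}\big|+C\sup_\Omega|\db h|.
\end{equation}
To see this, subtract from $he^{-(\tau-\tau_0)^2}$ the Cauchy transform of its $\db$ and use the maximum principle.

In the next lemma, $\zeta$ is one of the functions $y_j(1-Ke^{-\omega})$, $y_j^3$ or $y_j^{1/8}y_{j+1}^{7/8}$. For $\rho\ge1$, the region $\Omega$ is the neighbourhood of the real axis defined by $|\arg\zeta|\le\pi/2$ and $|\zeta|\ge\rho$.

\begin{lemma}\label{PL}
Assume that $|h|\le e^{N\re\zeta}$ and $|\db h|+N|\zeta\,\db\zeta|e^{N\re\zeta}\le1$ on $\Omega$, and that $h$ is qualitatively bounded on the real axis. Then
\[|h|\le C\exp(N\rho^2\re\zeta/|\zeta|^2)\quad\text{on }\Omega,\]
with $C$ an absolute constant.
\end{lemma}

\begin{proof}
The function $H:=he^{-N\rho^2/\zeta}$ satisfies $|H|\le1$ on $\partial\Omega$ and $|\db H|\le1$. Apply \eqref{max} to $H\exp(-\epsilon(e^{\mp i\pi/4}\zeta)^{3/2})$ on the two halves of $\Omega$, and let $\epsilon\to0$. This shows that $H$ is bounded. Now apply \eqref{max} to $H$.
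\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
On $D_j$ we compute the scales from $\varphi^{(1)},\dots,\varphi^{(j)}$, glued in the successive bands. This changes $y_i$, $i\ge j$, only near $B_j$, and there by $O(e^{-\epsilon\re y_j})$. So the estimates of Section \ref{flags} remain valid.

Call a symmetric smooth function $g$ on $D_j$ \textbf{admissible} if it agrees on $S_j$ with a $j$-packet, if $g=O(e^{N\re y_j})$ for some $N$, and if
\begin{equation}\label{adm}
\db g=O(e^{-N(\re y_j+V_j)})\quad\text{for every }N.
\end{equation}
The glued scales satisfy \eqref{adm}, by Lemma \ref{zones}(3,4). We prove the following by downward induction on $j$.

\emph{Claim.} If $g$ is admissible and null, then $g=O(e^{-Ny_j})$ on the real axis for every $N$. If it is admissible and not null, with first nonzero coefficient $c=c_a$, then $c$ is real and $ge^{a\cdot y}=c+O(e^{-\epsilon\re y_k})$ on $D_j$.

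We run through the exponents of $g$ in increasing order. Let $a\in\RR$ be the current one, and assume that the earlier coefficients are $O(e^{-N\re y_j})$ on $B_j$ for every $N$. We may delete them, so $ge^{ay_j}=O(e^{NE_{j+1}})$ on $B_j$.

\subsection*{Step 1: this bound holds on $D_j$}
Put $\Theta:=y_{j+1}+y_{j+1}^{1/4}\log\gamma_j$, or $\Theta:=0$ if $j=k$. By Lemma \ref{geom}(1), $\re\Theta\lesssim E_{j+1}$ on $D_j$ and $\re\Theta\asymp E_{j+1}$ on $B_j$. So, for some $N$ and $K$, the function $h:=ge^{ay_j-N\Theta}$ is bounded on $B_j(K)$, and it has bounded $\db$.

Let $2\kappa<1/K$. Where $\nu_j\ge\kappa$, the function $y_je^{\kappa\tau}$ has essentially nonnegative real part, and where $\nu_j\ge2\kappa$ this real part is $\gtrsim e^{\kappa x}\re y_j$. So \eqref{max} applies to $h\exp(-\epsilon y_je^{\kappa\tau})$ on the region $|\arg(y_je^{\kappa\tau})|\le\pi/2$, whose lateral boundary lies in the band and its conjugate. Letting $\epsilon\to0$, we find that $h$ is qualitatively bounded on the real axis.

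Next take $\zeta:=y_j(1-2Ke^{-\omega})$. Outside the band $\re y_j\lesssim\re\zeta$, so $h=O(e^{N'\re\zeta})$. To estimate $h$ at points with real part $x_0$, apply Lemma \ref{PL} with $\rho:=\zeta(x_0)^{1/2}$. Since $\ell_j'\gtrsim\ell_j$, the region $\Omega$ lies in $x\ge x_0-C$. We obtain $h=O(1)$ on $D_j$.

\subsection*{Step 2: passage to the next level}
Let $j<k$, and let $G$ be $ge^{ay_j}$ glued with $g_a$ in $B_j$. It is defined on $D_{j+1}$. The two glued functions differ by $O(e^{-\epsilon\re y_j})$ in the band, so
\begin{equation}\label{prec}
\db G=\begin{cases}O\big(e^{-c(\re^+y_j+V_j)}\big)&\text{where }|\eta|\lesssim1/\Lambda_j,\\ O\big(e^{-cP_{j+1}}\big)&\text{on }S_{j+1}.\end{cases}
\end{equation}
The glued scales on $D_{j+1}$ satisfy the same bounds. By Lemma \ref{zones}(3,4), $G$ satisfies \eqref{adm} at level $j+1$.

By Step 1, $G=O(e^{NE_{j+1}})$, and we now remove the logarithm from this bound. On the disc $|\tau-x|\le R:=1/\Lambda_{j+1}$, multiply $G$ by $(1-(\tau-x)^2/R^2)^A$, where $A$ is an integer larger than $CNy_{j+1}(x)^{1/4}$ and of that order. On the circle this factor has modulus $(2|\eta|/R)^A$. So \eqref{max} gives $G=O(e^{N'\re y_{j+1}})$ for $|\eta|\le R/2$. For larger $|\eta|$ we have $E_{j+1}\asymp\re y_{j+1}$ anyway.

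Thus $G$ is admissible. If $g_a$ is not null, the Claim for $G$ implies the Claim for $g$.

\subsection*{Step 3: a null coefficient is negligible}
Assume that $g_a$ is null, so that $G=O(e^{-Ny_{j+1}})$ on the real axis for every $N$. We show that
\begin{equation}\label{upgrade}
G=O(e^{-cV_j})\quad\text{on }B_j.
\end{equation}
As $\re y_j\lesssim V_j/K$ on $B_j(K)$, this permits us to delete $g_a$.

After multiplication by a constant and by $e^{-Ny_{j+1}}$, we may assume $|G|\le1$. We apply Lemma \ref{PL} several times to $Ge^{N\zeta}$. Suppose that $G$ decays qualitatively faster than all powers of $e^{-\zeta}$ on the real axis, and that $N\re\zeta$ is at most a small multiple of the exponent in \eqref{prec} wherever $\db G$ or $\db\zeta$ is nonzero on $\Omega$. Then the lemma gives
\begin{equation}\label{gain}
|G|\le C\exp\big(-N(1-\rho^2/|\zeta|^2)\re\zeta\big).
\end{equation}
Write $\gamma:=\gamma_j$ and $Y:=y_j^{1/8}y_{j+1}^{7/8}$. We first show that $G$ decays qualitatively faster than all powers of $e^{-Y}$. Fix a large $x_0$.

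\emph{Case 1: $P_{j+1}=\infty$, or $a_j$ and $a_{j+1}$ have the same level.} Then $\db G$ and $\db y_{j+1}$ are supported where $|\eta|\lesssim1/\Lambda_j$. Take $\zeta:=y_{j+1}(1-Ke^{-\omega})$ and $\rho:=\zeta(x_0-1/\Lambda_j(x_0))$. By Lemma \ref{geom}(2), we have $\gamma(x)\ge\gamma(x_0)-C$ on that support within $\Omega$. By Lemma \ref{zones}(3), we may take $N:=ce^{\gamma}/\gamma^2$ at $x_0$. The exponent in \eqref{gain} at $x_0$ then has size
\[\gtrsim Ny_{j+1}\Lambda_{j+1}/\Lambda_j\gtrsim y_j/\gamma^3\gg Y.\]

\emph{Case 2: $a_j$ and $a_{j+1}$ have different levels.} By Lemma \ref{zones}(4), the exponents in \eqref{prec} exceed $|y_{j+1}|^5$. With the same $\zeta$, $\rho:=\zeta(x_0)/2$ and $N:=\rho^3$, we get $|G|\le C\exp(-cy_{j+1}^4)$ on the real axis. So we may next take $\zeta:=y_{j+1}^3$ and $\rho:=\zeta(x_0)/2$. Let $i\ge j+1$ be the level of $a_j$. On $\Omega$ we now have $|\theta_i|\le\pi/6+o(1)$ and $y_i(x)\ge0.78\,y_i(x_0)$. Hence $\re\ell_j\ge0.8\,\ell_j(x)$ and $\ell_j(x)\ge0.77\,\ell_j(x_0)$. This allows $N:=y_j(x_0)^{1/2}$, which is much larger than $Y(x_0)=y_j(x_0)^{1/8+o(1)}$.

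For the uniform estimate, take $\zeta:=Y$ and $\rho:=Y(x_0)/2$. On $\Omega$ we have $|\eta|\lesssim1/\Lambda_j$, $\gamma(x)\ge\gamma(x_0)-C$ and
\[\re Y\lesssim\gamma'e^{-7\gamma/8}(\re^+y_j+V_j).\]
By Lemma \ref{geom}(3), we may take $N:=ce^{7\gamma/8}/\gamma'$ at $x_0$. At the points of $B_j$ with real part $x_0$, we have $\re Y\gtrsim|Y|\gamma'/\Lambda_j$. So \eqref{gain} gives \eqref{upgrade}.

\subsection*{Step 4: conclusion}
Let $j=k$. A null coefficient is then zero. If $g_a=c\ne0$, then $h:=ge^{ay_k}$ is bounded by Step 1, and it tends to $c$ on $B_k$ and to $\bar c$ on the conjugate band. By \eqref{max}, $(h-c)(h-\bar c)\to0$ qualitatively. As $h$ is real on the real axis, $c$ is real. Step 1 applied to $h-c$ gives the Claim.

For any $j$, if all coefficients are deleted, Step 1 applies with arbitrarily large $a$ and gives the first assertion of the Claim.

The theorem follows from the Claim for $f$ and for the functions $G$ along the branch $a$. If $f$ is null, let $N\to\infty$ in \eqref{gain}, with $\zeta=y_1(1-Ke^{-\omega})$. Both $f$ and $\zeta$ are holomorphic, so $f=0$.
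\end{proof}

\begin{cor}\label{limits}
\begin{enumerate}
\item If a packet tends to an analytic germ $c(t)$ as $x\to+\infty$, for all small real $t$ and large $n$, then it has limit $c$.
\item If $G$ has limit $c$, then $\partial G/\partial t_i$ has limit $\partial c/\partial t_i$.
\item Let $\wt G$ be obtained by gluing all versions of such a $G$. Then $\wt G-c$ and its gradient tend to $0$ on a tube.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), consider the leading term. For (2), use Lemma \ref{algebra}(3) and apply the theorem to $1+\partial(G-c)/\partial t_i$.

In (3), the theorem gives $\wt G-c=O(e^{-cV_k})$, since this difference vanishes outside $I_k(2K)$. The function $\db\wt G$ and its gradient tend to $0$. So the Cauchy--Pompeiu formula on discs of radius $1/\Lambda_k$ shows that the derivative of $\wt G-c$ along test curves tends to $0$. The derivatives in $t$ tend to $0$ by (2).
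\end{proof}

\section{Closure under implicit functions}\label{implicit}

\begin{prop}\label{pin}
Write $t=(t_1,t')$. Let $G$ be a packet with limit $c$, where $c(0)=0$ and $\partial_1c(0)\ne0$. There are a chart on the same flag with variables $t'$, and a packet $\psi$ with a limit in this chart, such that $t_1=\psi$ is the unique small real solution of $G=0$. The new scales are the old ones at $t_1=\psi$. This substitution takes packets to packets and limits to limits.
\end{prop}

\begin{proof}
We may assume $\partial_1c(0)=1$. By Corollary \ref{limits}(3), the map $t_1\mapsto t_1-\wt G$ has differential of norm at most $1/4$ in $t_1$, bounded in $t'$, and $o(1)$ in $\tau$. It is real on the real locus. Let $r_1$ be small, and let $(\tau,t')$ lie in a tube of much smaller radius. Comparing with the point $(x,\re t)$, we see that the map preserves the rectangle $|\re t_1|\le r_1$, $|\im t_1|\le r_1|\eta|$. Its fixed point $\wt\psi$ is symmetric and has bounded gradient.

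Substituting $\wt\psi$ in $\wt\varphi$ gives a frame. Its sectors and bands are the preimages of the old ones. By Lemma \ref{geom}, $E_j$ and $P_j$ are preserved up to bounded factors.

On $S_j$, we have $G^{(j)}=\wt G$ except near $B_j$. There the difference and its gradient are $O(e^{-\epsilon\re y_j})$, and a displacement of that size does not leave the sector or the tube, after adjusting $K$ and $r$. So $G^{(j)}=0$ has a solution $\psi^{(j)}$, equal to $\wt\psi$ on $S_j\cap I_j(1)$ and within $O(e^{-\epsilon\re y_j})$ of it elsewhere. We take $\varphi^{(j)}\circ\psi^{(j)}$ as the new versions.

We show by downward induction that $f\circ\psi^{(j)}$ is a $j$-packet whenever $f$ is. Conditions (i) and (ii) follow by implicit differentiation. For (iii), put $\Delta:=\psi^{(j)}-\psi^{(j+1)}$, which is $O(e^{-\epsilon\re y_j})$ on $B_j$. Let $\xi:=\exp(-y_j^{(j)}\circ\psi^{(j)})$. Taylor's formula gives, to every order,
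\begin{equation}\label{taylor}
f\circ\psi^{(j)}=\sum_{a,i}\xi^a\,\big(\partial_1^if_a\circ\psi^{(j+1)}\big)\frac{\Delta^i}{i!}\quad\text{on }B_j.
\end{equation}
Indeed, the terms with antiholomorphic derivatives are $O(e^{-cV_j})$, hence $O(e^{-N\re y_j})$ on $B_j(K)$ for large $K$.

For $f=G^{(j)}$, the left side and the term $a=i=0$ vanish. The coefficient of $\Delta$ is an invertible $(j+1)$-packet, by Lemma \ref{algebra}(2). Solving recursively, we get an expansion of $\Delta$ with positive exponents. Inserting it in \eqref{taylor} proves (iii) and the assertion on limits.
\end{proof}

We call this operation \textbf{pinning} $t_1$. We may also add ordinary variables on which nothing depends. A chart \textbf{has anchors} $(\tau,t)=(0,t_n)$ if the $t_n$ are real and tend to $0$, and $y_j=Y_j$ at these points. Pinning preserves the anchors if $G$ vanishes at them.

\begin{lemma}\label{extend}
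Consider a chart with anchors and a positive sequence $\rho_n\to0$ that is comparable to no monomial at the anchors. There is a chart with anchors on a larger flag, with at most one more variable, in which some monomial equals $\rho_n$ at the anchors. The old packets remain packets, with the same leading terms.
\end{lemma}

\begin{proof}
Apply Lemma \ref{insert}(1) to $-\log\rho_n$. For a new dependent scale, take $\varphi=0$ if its relation is exact, and a constant plus a new variable otherwise. Decrease $\omega_n$ if necessary. The old scales are unchanged.

Suppose that $y_*$ is inserted between $y_j$ and $y_{j+1}$. The two new sectors lie in the old $S_{j+1}$, and $E_{j+1}\lesssim E_*$ on $S_*$. If $y_*$ is free, the old and new values of $P$ are infinite. If it is dependent, so are its neighbours, and $|y_*|/\Lambda_*\lesssim|y_j|/\Lambda_j$ by Lemmas \ref{geom}(1) and \ref{zones}(1). So an old $(j+1)$-packet is a packet at both new levels, and is its own expansion in $B_*$. Insertion at either end of the flag is similar.
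\end{proof}

\section{Elimination}\label{elim}

\begin{thm}\label{eliminate}
Let $f$ be a packet that vanishes at the anchors of a chart. By finitely many additions of variables, pinnings and enlargements of the flag, all preserving the anchors, we can reach a chart in which $f=0$.
\end{thm}

\begin{proof}
Assume $f\ne0$, and let $g$ be its quotient by its leading monomial. Then $g$ has a limit $c\ne0$, and $c(0)=0$. A \textbf{weighting} of an analytic germ is a system of local coordinates, with weights $w_1\ge w_2\ge\dots\ge0$, in which every term of its Taylor series has weight at least $1$.

\subsection*{Step 1: a weighting of $c$}
Suppose that $w_1,\dots,w_{j-1}$ have been chosen, and that we obtain a weighting by giving all remaining variables the weight $w_{j-1}$. Consider the terms $t^\alpha$ of $c$ with $\sum_{i<j}\alpha_iw_i<1$. If there are none, stop, put $r:=j-1$, and give the remaining variables $t''$ the weight $0$. Otherwise, put
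\begin{equation}\label{weights}
w_j:=\max_\alpha\frac{1-\sum_{i<j}\alpha_iw_i}{\sum_{i\ge j}\alpha_i}.
\end{equation}
This is at most $w_{j-1}$. Choose $\alpha$ attaining the maximum, renumber so that $\alpha_j>0$, and let $\beta$ be $\alpha$ with $\alpha_j$ decreased by one. The limit of $\partial^\beta g$ vanishes at $0$ and has nonzero derivative in $t_j$. We make $\partial^\beta g$ the new coordinate $t_j$, by adding a variable and pinning the old one. Giving all variables from $t_j$ on the weight $w_j$ again yields a weighting, since $w_j$ is the least weight in use.

Say that a vector field has \textbf{type $i$} if it annihilates the first $i-1$ coordinates. In the final coordinates, for each $j\le r$,
\begin{equation}\label{contact}
t_j=\delta_1\cdots\delta_pg,
\end{equation}
where the $\delta$'s have types $i_1,\dots,i_p\le j$ with $w_{i_1}+\dots+w_{i_p}=1-w_j$, and their coefficients are packets with limits.

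\subsection*{Step 2: blowing up}
Let $g_\alpha$ be the Taylor coefficients of $g$ in $t_1,\dots,t_r$. They are packets in the chart obtained by pinning these variables to $0$. For $w\cdot\alpha<1$ they have limit $0$, so each nonzero one has a small leading monomial $m_\alpha$. Let $\rho_n$ be the largest value at the $n$th anchor of the functions $|t_i|^{1/w_i}$, $i\le r$, and $m_\alpha^{1/(1-w\cdot\alpha)}$. If $\rho_n=0$ for all $n$, then $g_0=0$ and $t_1,\dots,t_r$ vanish at the anchors, so pinning them finishes the proof.

Otherwise, let $m$ be a monomial comparable to $\rho_n$ at the anchors, using Lemma \ref{extend} if necessary. Let $X_i^0$ be the limit of $t_i/m^{w_i}$ at the anchors. Add the variables $X_i-X_i^0$, and pin $t_i$ by $t_i=m^{w_i}X_i$, for $i\le r$.

If $y_j$ is the scale at the level of $m$, then $\partial\log m/\partial t_i=O(y_j^2)$ on the real locus, by Lemma \ref{geom}. Hence $m$ changes by a factor $1+o(1)$ between the real points $(m^wX,t'')$ and $(0,t'')$. By Taylor's formula and Corollary \ref{limits}(1), $g/m$ has a limit
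\[P=\sum_{w\cdot\alpha\le1}p_\alpha(t'')X^\alpha.\]
For $w\cdot\alpha=1$, the $p_\alpha$ are the coefficients of $c$, so $P\ne0$. For $w\cdot\alpha<1$, we have $p_\alpha\ne0$ exactly when $m_\alpha=m^{1-w\cdot\alpha}$. By the choice of $\rho_n$,
\begin{equation}\label{notvertex}
X^0\ne0,\quad\text{or}\quad p_\alpha\ne0\text{ for some }\alpha\text{ with }w\cdot\alpha<1.
\end{equation}

Multiply a field of type $i$ in \eqref{contact} by $m^{w_i}$. By the same bound on $\log m$, the product has a limit in the new chart, which is a field of type $i$ in $X$, and it takes $\log m$ to a packet with limit $0$. By Corollary \ref{limits}(2), \eqref{contact} therefore yields
\begin{equation}\label{contact2}
X_j=\bar\delta_1\cdots\bar\delta_pP,
\end{equation}
with analytic vector fields of the same types.

\subsection*{Step 3: the weights increase}
We claim that every weighting $(z,w')$ of $P$ at $(X^0,0)$ satisfies $w'>w$ lexicographically. Suppose $w'\le w$. We show by induction on $j\le r$ that we can arrange $z_j=X_j$ and $w_j'=w_j$.

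Assume this for smaller indices, so that $w_j'\le w_j$. A field of type $i\le j$ lowers the $w'$-order by at most $w_i'\le w_i$. By \eqref{contact2}, $X_j$ has order at least $w_j$. So it vanishes at the point. Its differential involves some $dz_i$ with $i\ge j$, which forces $w_i'=w_j'=w_j$. Replacing $z_i$ by $X_j$ does not change the filtration by order, and the induction continues. It follows that $X^0=0$ and that $(X,w)$ is a weighting of $P$. This contradicts \eqref{notvertex}.

If the flag was enlarged, then $m$ involves a new scale. In that case $P$ is weighted homogeneous, and some $X_i$ equals $\pm1$ at all anchors. We then pin $X_i$ as well. Near $X^0$, the germ $P$ is a unit times the pull-back of its restriction under a submersion, so the claim also holds for the restriction. Thus the number of variables never increases.

Now repeat the three steps. The weight vectors increase strictly and have bounded length. But once $w_1,\dots,w_{j-1}$ are fixed, the numerator in \eqref{weights} takes finitely many values, so $w_j$ cannot increase infinitely often. Hence the process stops.
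\end{proof}

\section{The construction}\label{construction}

\subsection*{The models}
The coefficient functions below are real analytic and depend on a parameter $\mu\in[-1,1]^m$. They are holomorphic on the polydisc of radius $100$ in all their arguments, and bounded there by a sufficiently small constant. The prescribed boundary values are components of $\mu$.

A \textbf{saddle model} is a system
\[dX_i/ds=\kappa_i\,(X_i+Q_i(X,\mu)),\qquad0\le s\le L,\]
with $Q=O(|X|^2)$, $L\ge1$ and $\kappa_i=\alpha_i+\beta_i\lambda$. Here $\lambda=W/L$ ranges over a compact interval on which no $\kappa_i$ vanishes. We prescribe $X_i(0)$ if $\kappa_i<0$ and $X_i(L)$ if $\kappa_i>0$. The \textbf{model functions} are the other boundary values, as functions of $(W,L,\mu)$.

The other models have a base, with coordinate $w$, of one of two kinds.
\begin{itemize}
\item An \textbf{annulus}: $0\le w\le W$, with $L\ge1$ and $\lambda:=W/L\ge C$. We put $\sa:=e^{-w/\lambda}$, $\sbb:=e^{(w-W)/\lambda}$, $\varrho:=1$ and $\varpi:=\lambda$.
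\item A \textbf{sector}: $w_0\le w\le w_1$, with either orientation. We put $\sa:=(w_0/w)^{1/p}$, $\sbb:=(w/w_1)^{1/p}$, $\varpi:=w$ and $\varrho:=1+c\,\sa^p$, where $c$ is a small multiple of a component of $\mu$. We require $W:=\int_{w_0}^{w_1}\varrho\,dw\ge w_0\ge C$.
\end{itemize}
Let $\partial:=\pm\varrho^{-1}d/dw$ be the derivative along the oriented base. The equation is one of
\begin{align}
\partial z&=-z-z^2F(z,\sa,\sbb,\mu)-\varpi^{-2}F_0(z,\sa,\sbb,\mu),\tag{A}\\
\partial u&=-u(1+F),\quad\partial v=v(1+F),\quad F=F(u,v,\sa,\sbb,\mu).\tag{T}
\end{align}
In (A) over an annulus, we require $F_0(z,0,0,\mu)=0$. In (T), we require $F(0,0,\sa,\sbb,\mu)=0$; note that $uv$ is constant. We prescribe $z$ or $u$ at the initial point and $v$ at the final point. The model function is the final value of $z$ or $u$, as a function of $(W,L,\mu)$ or of $(W,w_0,\mu)$.

In all cases, the integral equations form a contraction, also for nearby complex data. So the model functions are analytic near their closed domains. We let $\R$ be the expansion of $\RR_{\mathrm{an},\exp}$ by all model functions.

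\subsection*{The initial chart}
Let $p_n\in\RR^d$ be an unbounded sequence. Suppose that the arguments of each model under consideration are distinct coordinates of $p_n$ and lie in its domain. For an annulus, suppose that $\lambda$ and $\lambda^4$ are coordinates too.

By the subtraction in Lemma \ref{insert}, choose incomparable scales such that each coordinate is a linear combination of them plus a convergent sequence. Add the scales needed to express their logarithms in the same way. By Lemma \ref{insert}(2), all these scales are dependent in some flag. Give each dependent scale outside the towers, and each coordinate $X_i$, its own variable:
\[\varphi_j:=\varphi_j^0+t_j,\qquad X_i:=b_i\cdot y+X_i^0+t_i.\]
This is a chart with anchors, at which $X=p_n$. The $X_i$ and $e^{X_i}$ are packets. If $X_i$ is unbounded, it is a monomial times a packet with invertible limit, and $\log|X_i|$ is a packet too. The level of $X_i$ means that of $b_i$.

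\begin{prop}\label{models}
The model functions, evaluated in the initial chart, are packets.
\end{prop}

If the arguments are bounded, this is Lemma \ref{algebra}(2). Otherwise, let $j_0$ be the highest level of an argument. We shall show that the model function $f$ is holomorphic and bounded near $D_{j_0}$. It is then its own expansion in the bands $B_j$ with $j<j_0$, and it remains to expand it in $B_{j_0}$.

\subsection*{Saddle models}
This case includes annuli with bounded $\lambda$, in the time $s=w/\lambda$ and with $\sa^{1/2},\sbb^{1/2}$ as additional unknowns. Let $\lambda\to\lambda_0$ and $\epsilon:=\lambda-\lambda_0$. Then $\epsilon L=W-\lambda_0L$ is bounded or has level greater than $j_0$.

On $D_{j_0}$, use the polygonal path through $0$, $l$, $L-l$, $L$, where $l:=\re L/4$. The integral equations contract in the norm $\sup|X|e^{c\min(\re s,\re(L-s))}$. On the two real pieces this is because $Q$ is small. On the middle piece, $Q$ contributes an extra factor $e^{-cl}\ll1/|L|$. So $f$ is holomorphic and bounded.

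Let $X_+$ and $X_-$ be the stable and the unstable coordinates, and fix $N$. A holomorphic change of coordinates near $0$, holomorphic in $(\epsilon,\mu)$, reduces the nonlinear part to a polynomial of $\lambda_0$-resonant terms plus $O(|X_+|^N|X_-|^N)$. To obtain it, straighten the invariant manifolds and normalize a long jet. Then remove the remaining terms of degree less than $N$ in $X_-$, or in $X_+$, order by order. This means solving linear equations along the stable or the unstable manifold, and the long jet makes the integrals converge.

The solution is in this coordinate neighbourhood for $s$ between $T$ and $L-T$, with $T$ fixed. Dropping the remainder there causes an error $O(e^{-cN\re L})$.

In the polynomial system, divide the stable $X_i$ by $e^{\kappa_is}$ and the unstable $X_i$ by $e^{\kappa_i(s-L)}$. The terms involving only $X_+$, or only $X_-$, form triangular systems, and the mixed terms acquire a factor $O(e^{-c\re L})$. The remaining exponentials $e^{\beta\epsilon s}$ are $e^{o(\re L)}$. So finitely many iterations, each solving the triangular part exactly, reach any prescribed order.

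The iterates at the endpoints are polynomials in the data, in $L$, in the exponentials $e^{-\kappa_iL}$ and their inverses, and in iterated integrals of the $e^{\beta\epsilon s}$, with coefficients holomorphic in $(\epsilon,\mu)$. Such an integral is a power of the length of the interval times an entire function of $\epsilon$ times that length. This entire function is a combination of exponentials with Laurent polynomial coefficients. So the integral is a packet involving only levels beyond $j_0$, whether or not $\epsilon L$ is bounded.

Finally, the new stable data at time $T$ are holomorphic functions of $\mu$, $\epsilon$ and the new unstable coordinates there, which are $O(e^{-c\re L})$. The same holds with the roles exchanged at $L-T$. Iteration and Taylor's formula give an expansion of $f$ to order $cN$, valid on all of $D_{j_0}$. Its coefficients are real packets involving only levels beyond $j_0$. By Theorem \ref{sep}, such a packet is zero if it is $O(e^{-cy_{j_0}})$. So the coefficients do not depend on $N$, and $f$ is a packet.

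\subsection*{Normal forms}
For (A), we seek a small solution $h(w)$ of the equation. Then $u:=z-h$ satisfies $\partial u=-u(1+G)$, with $G=G(u,w)$ small, and there is no $v$. For (T), put $G:=F$. Let $D:=u\partial_u-v\partial_v$, and let $\Pi$ remove from a power series the terms in the kernel of $D$. If
\begin{equation}\label{hom}
\partial\chi-D\chi=\Pi\big(G(1+D\chi)\big),\qquad\kappa:=(1-\Pi)\big(G(1+D\chi)\big),
\end{equation}
then, along solutions, $ue^\chi$ and $ve^{-\chi}$ have logarithmic derivatives $\mp(1+\kappa)$. Hence
\begin{equation}\label{transfer}
(ue^\chi)_{\rm final}=e^{-W-I}(ue^\chi)_{\rm initial},\qquad I:=\int\kappa\varrho\,dw,
\end{equation}
and similarly for $v$. In (A), $h$ and $\kappa$ are $O(\varpi^{-2})$. In (T), $\kappa$ is divisible by $uv$. By the implicit function theorem, \eqref{transfer} expresses $f$ holomorphically through $e^{-W}$, $I$, and the values of $h$ and $\chi$ at the two ends.

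A \textbf{lens} is the region in the $w$-plane between two $1$-Lipschitz graphs with the same two endpoints, its vertices. Each of its points is joined to both vertices by such graphs. So, for a nonzero integer $m$, integration from one vertex inverts $\partial-m$ on bounded holomorphic functions, with norm at most $C/|m|$. It also respects the weight $|w|^2$ on the lenses used for sectors.

Therefore the equation for $h$ is a contraction. So is \eqref{hom}, as an equation for $D\chi$ in the norm $\sum\sup|\chi_{ij}|10^{i+j}$. For a fixed lens, the solutions are holomorphic in the parameters. Using an exponential weight in the same estimate, we see that \emph{any two small solutions on a lens differ by $O(e^{-cd})$ at horizontal distance $d$ from the vertices}.

We now show that, for both bases,
\begin{equation}\label{Phi}
f=\Phi(\xi)+O(e^{-c|W|})\quad\text{on }B_{j_0},
\end{equation}
where $\xi$ is a tuple of packets with limits. One component of $\xi$ is $\varepsilon:=w_0^{-1/p}$ or $\varepsilon:=1/\lambda$, and $\Phi$ is defined for $\varepsilon$ in a sector. We also construct a function $\Phi^\flat$ that is smooth for $\varepsilon$ in a disc about $0$ and holomorphic in the other arguments. With $X:=w_0$ or $X:=\lambda$, all derivatives of $\db\Phi^\flat$ will be $O(e^{-c|X|})$, and so will those of $\Phi-\Phi^\flat$ for $\arg X$ near $\pi/2$.

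\subsection*{Sectors}
Put $\rho:=(w_0/w_1)^{1/p}$. The ratio $w_1/W$ is holomorphic in $w_0/W$ and $(w_0/W)\log(W/w_0)$. So $\rho$ and $\rho\log\rho$ are packets with limits. Let $-\pi/8<\arg w_0<5\pi/8$. The \emph{large lens} is
\[\max\big(|w_0|/10-|\re w|,\ |\re w|-10|w_1|\big)<\im w<10|w_1|-|\re w|.\]
On $D_{j_0}$, it contains the path from $w_0$ to $w_1$ on which $\int\varrho\,dw$ runs through the segment $[0,W]$. So \eqref{transfer} is exact, and $f$ is holomorphic and bounded there.

Now let $0<|\rho|\le1$, with $\arg\rho$ arbitrary. Use the large lens at $w_0$ and along the ray from $w_0$ to the circle $|w|=|w_1|$. Continue along this circle to $w_1$, using at each point a square lens of size $|w_1|/2$ centred there. Different choices agree up to $O(e^{-c|w_1|})$.

For fixed $w_0$, the equation depends on $\rho$ in a single-valued way. So, up to this error, the data at both ends are single-valued, and $I$ changes by the integral over $p$ turns of the circle when $\arg\rho$ increases by $2\pi$. Thus $I=I_0+J\log\rho$, with $I_0$ and $J$ single-valued. We patch the local holomorphic determinations by a partition of unity in $(\log w_0,\log\rho)$.

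In (A), $I_0$ and $J/\rho$ are bounded and small. In (T), the same holds for $\rho I_0/(uvw_1)$ and $J/(uvw_1)$, and $uv=O(e^{-W})$. So \eqref{transfer} gives \eqref{Phi}, with
\[\xi:=\big(e^{-W},\ e^{-W}w_1/\rho,\ \rho\log\rho,\ \rho,\ \varepsilon,\ \mu\big).\]
The function $\Phi$ is bounded, and holomorphic except in $\rho$ and $\varepsilon$. All derivatives of $\db\Phi$ are $O(e^{-c|w_1|})$, so they are flat at $\rho=0$. By the Cauchy--Pompeiu formula, $\Phi$ is smooth at $\rho=0$, and its derivatives are bounded by powers of $|w_0|$.

On the circle $|\rho|=1$, square lenses suffice. They give a function that is single-valued in $\varepsilon$, for arbitrary $\arg w_0$, with errors $O(e^{-c|w_0|})$. Let $\Phi^\flat$ be its Cauchy integral in $\rho$ over this circle. The Cauchy--Pompeiu formula, in $\rho$ and then in $\varepsilon$, gives the stated properties.

\subsection*{Annuli}
Here $\lambda$ is unbounded. For $|\arg W|\le\pi/4$, the integral equations contract on the segment $[0,W]$, so $f$ is holomorphic and bounded.

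Now let $0<\arg\lambda<5\pi/8$ and $\vartheta:=\sin\arg\lambda$. We seek $h$ and $\chi$ as power series in $u,v,\sa,\sbb$. The operator $\partial$ multiplies $\sa^i\sbb^j$ by $(j-i)/\lambda$, so the inverse of $\partial-m$ has norm at most $1/\vartheta|m|$. If $\vartheta\ge1/10$, the equations contract on a fixed polydisc.

Put $q:=e^{-L}$. Termwise integration gives $I=W\bar\kappa+\lambda(\kappa^*_{\rm final}-\kappa^*_{\rm initial})$, where $\bar\kappa$ consists of the terms of $\kappa$ that depend on $\sa,\sbb$ only through $\sa\sbb=q$. In (A), $\bar\kappa=O(q/\lambda^2)$, because $F_0$ vanishes at $\sa=\sbb=0$. In (T), $\kappa=O(uv)$. So \eqref{transfer} gives $f=\Phi(\xi)$, with $\Phi$ holomorphic and bounded and
\[\xi:=\big(\lambda e^{-W},\ We^{-W},\ q,\ Lq,\ \varepsilon,\ \mu\big).\]

If $\vartheta<1/10$, the equations contract on the polydisc with radii $\vartheta^2$ in the fibre variables and $\vartheta^4$ in $\sa,\sbb$. We extend the normal form to the two ends of the base by following the flow for the real time $T:=C\log(1/\vartheta)$ in $s=w/\lambda$. The solutions stay bounded and enter this polydisc, provided that $|q|\le e^{-CT}$ and that the initial $v$ and the final $u$ are at most $e^{-C|\lambda|T}$. So $\Phi$ is holomorphic and bounded on a polydisc with radii $e^{-C|\lambda|T}$ in its first two arguments and $e^{-CT}$ in the next two. The power series are unique, so $\Phi$ does not depend on $T$ and is holomorphic in $\lambda$.

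Where $\arg W\ge\pi/5$, and in the later sectors up to the level of $\lambda$, we have $\arg\lambda\gtrsim\eta$. In this range the case $\vartheta<1/10$ occurs only if $W\gg\lambda^4$, and only on sectors $S_j$ with $y_j\gtrsim\lambda^4$. Since $\lambda^4$ has its own level, the logarithms of the reciprocal radii are $O(E_j)$ on those sectors and $O(E_{j+1})$ on their bands. Moreover, $\re L\gg T$ as long as $q$ has not been expanded, and $\re W\gg|\lambda|T$ on $D_{j_0}$. So the arguments lie well inside the polydisc, and the derivatives of $\Phi$ satisfy the bounds of Definition \ref{packet}(i). The two descriptions of $f$ agree for $\pi/5\le\arg W\le\pi/4$, by uniqueness for the boundary problem.

For arbitrary $\arg\lambda$, solve the equations on a square lens of size $|\lambda|/2$ about $0$, with coefficients evaluated at $(\sa e^{-w/\lambda},\sbb e^{w/\lambda})$. The values at $w=0$ are holomorphic in $(\sa,\sbb)$. Up to $O(e^{-c|\lambda|})$, they are holomorphic and single-valued in $\lambda$, and they equal the power series above when $\vartheta\ge1/10$. The same formulas, after patching in $\log\lambda$, give $\Phi^\flat$.

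\begin{proof}[End of the proof of Proposition \ref{models}]
Let $i$ be the level of $X=w_0$ or $X=\lambda$, with $i:=k+1$ if $w_0$ is bounded. For $j>j_0$, put $\Phi_j:=\Phi$ if $j\le i$ and $\Phi_j:=\Phi^\flat$ otherwise. We show by downward induction that every holomorphic derivative of $\Phi_j$, evaluated at the version $\xi^{(j)}$, is a $j$-packet. Condition (i) has been checked.

For (ii), the derivatives of $\db\Phi_j$ at $\xi^{(j)}$ vanish, or else they are $O(e^{-c|Z|})$, where $Z\in\{W,X\}$ has level less than $j$ and $\log Z$ has level at least $j$. In the latter case, all scales between these two levels are dependent, and $|Z|\gtrsim|y_{j-1}|\ge P_j$ on $S_j$.

For (iii), replace $\Phi$ by $\Phi^\flat$ if $j=i$, with an error $O(e^{-c|y_j|})$ on $B_j$. Then apply Taylor's formula at $\xi^{(j+1)}$. The antiholomorphic terms are negligible as in \eqref{taylor}. The same step at $j=j_0$, applied to \eqref{Phi}, expands $f$.
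\end{proof}

\begin{thm}\label{omin}
The structure $\R$ is o-minimal.
\end{thm}

\begin{proof}
Compose each model function and each restricted analytic function with an everywhere defined rational map from some $\RR^d$ onto its domain, built from $x^2$ and $2x/(1+x^2)$. These total analytic functions, together with $\exp$ and all their derivatives, generate $\R$.

\emph{The zero set of a term has finitely many isolated points.} Suppose not. By analyticity, there is an unbounded sequence $p_n$ of isolated zeros. Adding coordinates that are determined by the given ones, we may assume that the term is a polynomial in the coordinates and in values, at tuples of distinct coordinates, of $\exp$, of restricted analytic functions and of derivatives of model functions.

In the initial chart, $\partial/\partial t_i$ acts as $\partial/\partial X_i$. So the term is a packet, by Proposition \ref{models} and Lemma \ref{algebra}. By Theorem \ref{eliminate}, it vanishes identically in some chart with the same anchors. For large $n$, the curve $x\mapsto X(x,t_n)$, $x\ge0$, starts at $p_n$ and consists of zeros. It is not constant, since some coordinate is asymptotic to a multiple of a scale. This is a contradiction.

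\emph{The number of regular zeros $x$ of a square system of terms $F(x,\mu)=0$ is bounded in $\mu\in\RR^m$.} We argue as in \cite{O}, by induction on $m$; the case $m=0$ was just proved. Write $\mu=(\mu',\mu_m)$, and let $M_{\mu'}$ be the closed smooth curve in the variables $(x,z,\mu_m)$ given by $F=0$ and $z\det\partial_xF=1$. The coordinate $\mu_m$ is injective on each of its components, so it suffices to bound their number.

Suppose that this number is unbounded along a sequence of values $\mu'$. By Sard's theorem, there is one point from which the squared distance is a Morse function on all these curves. Its minima on the components are regular zeros of a square system with parameter $\mu'$. This contradicts the inductive hypothesis.

Finally, the number of components of a set $f(x,\mu)=0$ is bounded by the number of nondegenerate critical points of a linear function on a compact smooth level set of $f^2+\epsilon|x|^2$. These are regular zeros of a square system with parameters. So Fact \ref{wilkie} applies.
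\end{proof}

\section{Definability of flows}\label{flows}

Let $\KK$ be a sufficiently saturated elementary extension of the real field with all its relations, and let $\LL$ be a $|\KK|^+$-saturated elementary extension of $\KK$. Until the end of the proof of Proposition \ref{leaf}, ``subanalytic'' and ``definable'' allow parameters from $\KK$. Fix a family of equations $f$, a parameter $\mu\in\KK^m$ and an internal solution $y=\Gamma(x)$ on a closed interval.

\begin{prop}\label{leaf}
The function $\Gamma$ is definable in $\R$.
\end{prop}

Fix $P=(x,y)$ on the graph of $\Gamma$, with $x\in\LL\setminus\KK$. An \textbf{arc} is the part of the graph over an interval that contains $x$ and has endpoints in $\KK$. By compactness, it suffices to define some arc.

\emph{Every subanalytic set containing $P$ contains an arc.} Indeed, let $\theta$ be subanalytic. On an interval where $\theta'-f(x,\theta,\mu)$ has constant sign, $\Gamma-\theta$ vanishes identically or at most once. Now apply cell decomposition. In particular, we may assume that $y$ is not in the subanalytic closure $\KK\langle x\rangle$.

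\subsection*{Coordinates}
Let $E\subseteq\LL$ be closed under subanalytic functions, and let $y\notin E$. We call $y$ \textbf{annular} over $E$ if, for some $\theta\in E$, the distance $|y-\theta|$ is not within a finite factor of any element of $E$. Its coordinate is then $s:=\log|y-\theta|$, and the \textbf{monomials} are the $ce^{\alpha s}$ with $c\in E$ and $\alpha$ rational. For any other $\theta_1\in E$, the difference $y-\theta_1$ is a monomial times $1+$ an infinitesimal monomial.

Otherwise $y$ is \textbf{round}, and the monomials are the elements of $E$. Then each $y-\theta_1$ is an element of $E$ times $1+$ an infinitesimal. We use a coordinate $s:=(y-\theta)/\rho$, with $\theta,\rho\in E$, where $|y-\theta|\ll\rho\ll|y-\theta_1|$ for the finitely many centres $\theta_1$ in use.

By Fact \ref{prep}, each of finitely many given subanalytic functions over $E$ is, near $y$, zero or a monomial times a \textbf{unit}. This means a real convergent power series with constant term $1$ in infinitesimal monomials and, in the round case, in an infinitesimal multiple of $s$. We apply this first to $y$ over $\KK\langle x\rangle$ and then to $x$ over $\KK$.

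If an annular coordinate $s$ parametrizes an arc, then it varies by an infinite amount on every arc. Consequently,
\begin{equation}\label{slow}
\text{if a subanalytic $z$ is finite at $P$, then $dz/ds$ is infinitesimal at $P$.}
\end{equation}

\begin{lemma}\label{forms}
Some arc is definable if, near $P$, the equation has one of the following forms. In the first two, $\sigma$ is a round or annular coordinate and $A$ is an infinite monomial in $\sigma$.
\begin{enumerate}
\item $dz/d\sigma=AF$. Here $z$ is infinitesimal and $F$ is analytic in $z$ and in the arguments of a unit in $\sigma$, with $F(0)=0$ and $F_z(0)\ne0$.
\item $ds/d\sigma=AF$. Here $s$ is annular, $A>0$, and $F$ is a unit whose infinitesimal monomials $ce^{\alpha s+\beta\sigma}$ have $\alpha\beta\ge0$ (and $\beta=0$ if $\sigma$ is round).
\item $dz/ds=G$. Here $s$ is annular, $z$ is infinitesimal, and $G$ is analytic in $z$ and in infinitesimal monomials in $s$, and vanishes when these monomials do.
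\end{enumerate}
\end{lemma}

\begin{proof}
Take an arc on which all the infinitesimal quantities, including $1/A$, are less than a small real number, and fix a $\KK$-point $P_1$ on it. It suffices to identify the passage between $P_1$ and a variable point of a smaller arc with a model, whose arguments are definable functions of that point. By uniqueness of solutions, the model function then defines the smaller arc.

In (1), translate $z$ three times by the zero of the right side. Each translation gains a factor $1/A$, so the equation becomes
\[dz/d\sigma=AB\,(z+z^2F+A^{-3}F_0),\]
with $B$ independent of $z$ and equal to a nonzero real times a unit. If $\sigma$ is annular and $A$ is constant, then $F_0$ comes from a $\sigma$-derivative, so it vanishes when the nonconstant monomials do. In (2), let $B$ be $F$ with the monomials having $\alpha\ne0$ set equal to zero. In both cases, we normalize $AB\,d\sigma$ by termwise integration.
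\begin{itemize}
\item Let $\sigma$ be annular and $A$ constant. Then $AB\,d\sigma=\pm\lambda\,d\tilde\sigma$, with $\tilde\sigma-\sigma$ analytic in the infinitesimal monomials. The base is an annulus.
\item Let $\sigma$ be annular and $A$ nonconstant. A primitive is a real multiple of $A$ times a unit, plus $c_1\sigma$, where $c_1/A$ is infinitesimal. By the implicit function theorem, $AB\,d\sigma=\pm(1+c_2/w)\,dw$, where $w$ is a real multiple of $A$ times a unit and $c_2/w$ is infinitesimal. The base is a sector.
\item Let $\sigma$ be round. Then $w:=\pm\int AB\,d\sigma$ is an analytic coordinate. If it changes by a finite amount between $P_1$ and $P$, which is possible only in (1), then the equation is regular in $w$ and some arc is subanalytic. Otherwise, choose the sign and the origin of $w$ so that $w(P_1)$ is large and $w\ge2w(P_1)$ on a smaller arc. The base is a sector with $p=1$ and no dependence on $\sa$.
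\end{itemize}
In the annular cases, $P$ is infinitely far from $P_1$, so the inequalities required of the base hold on a smaller arc.

In (2), rescale $s$ so that the exponents $\alpha$ are integers. Let $u$ and $v$ be the multiples of $e^{-s}$ and $e^s$ that equal $1$ at the initial and the final point, respectively. In all cases, each infinitesimal monomial is a power product of $u,v,\sa,\sbb$ times its value at one end of the passage. We take these small values as parameters and, in (1), rescale $z$. This gives models (A) and (T).

In (3), let $\Pi$ remove the terms that are constant in $s$. By contraction, solve $\partial_sh=\Pi G(\tilde z+h)$ for a power series $h=\Pi h$ in $\tilde z$ and the monomials. Put $N(\tilde z):=(1-\Pi)G(\tilde z+h)$. The substitution $z=\tilde z+h$ turns the equation into
\[(1+h_{\tilde z})\,d\tilde z/ds=N(\tilde z),\]
where $N$ and $N'$ are infinitesimal. If $\tilde z$ is constant on an arc, that arc is subanalytic.

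Otherwise, let $\sigma$ be the coordinate of $\tilde z$ over $\KK$. Then $ds/d\sigma$ is a monomial $A$ in $\sigma$ times a unit, and we have form (2) if $A$ is infinite. Suppose that $A$ is finite. If $\sigma$ is round, or if $A$ is not constant, then $s$ varies by a finite amount on some arc, which is impossible. If $\sigma$ is annular and $A$ is constant, then $N'\asymp1/A$ is not infinitesimal, which is also impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{leaf}]
Let $s$ be the coordinate of $x$ over $\KK$.

\emph{Case 1: $y$ is round over $\KK\langle x\rangle$.} Write $y=\theta(x)+\rho z$, with $\rho$ a monomial in $s$ and $d\log\rho/ds=\beta$. Preparing $\partial f/\partial y$ and the functions of $x$, we get
\[dz/ds=bU_1+(aU_2-\beta)z.\]
Here $a$ and $b$ are monomials in $s$ or zero, and $U_1,U_2$ are units.

Let $x$ be round, so that $\beta=0$. If $a$ and $b$ are finite, the equation is regular. If $b$ is infinite and $a=O(b)$, the equation for $s$ as a function of $z$ is regular. In both cases some arc is subanalytic. Otherwise we have form (1).

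Let $x$ be annular. By \eqref{slow}, $dz/ds$ is infinitesimal. If $a$ is infinite, then $b/a$ is infinitesimal and we have form (1). If $a$ is finite, then $b$ is infinitesimal and $dz/ds=\kappa z+G$, with $\kappa$ real and $G$ as in form (3). This is form (3) if $\kappa=0$. If $\kappa\ne0$, translate $z$ by the equilibrium at which the nonconstant monomials are set to zero. Taking the square roots of these monomials as further unknowns, we obtain a saddle model.

\emph{Case 2: $y$ is annular, with coordinate $w$, and $x$ is round.} Then $ds/dw$ is a monomial in $w$ times a unit, and it is infinitesimal by \eqref{slow}. This is form (3).

\emph{Case 3: both are annular.} No nontrivial rational combination of $s$ and $w$ is at finite distance from $\KK$. The derivative $dw/ds$ is a monomial $ce^{\alpha s+\beta w}$ times a unit. Exchanging $s$ and $w$ if necessary, we may assume that it is finite, with standard part $\lambda_0$.

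Suppose that $\lambda_0$ is irrational. Then $dw/ds=\lambda U$, with $\lambda\in\KK$ and $U$ equal to $1$ when the nonconstant monomials $X_i$ vanish. These satisfy $dX_i/ds=(\alpha_i+\beta_i\lambda U)X_i$, with $\alpha_i+\beta_i\lambda_0\ne0$. We include two independent monomials among them, and we have a saddle model.

Suppose that $\lambda_0$ is rational. Replace $w$ by $w-\lambda_0s$ and prepare again, so that the monomial is infinitesimal. If $\alpha\ne0$, its logarithmic derivative in $s$ is close to $\alpha$ on some arc. Then $w$ varies by a finite amount there, which is impossible. So $ds/dw$ is an infinite monomial in $w$ times a unit, and we may assume that it is positive. Replacing $s$ by $s-Cw$, for a large integer $C$, makes $\alpha\beta\ge0$ for all the infinitesimal monomials involved. This is form (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Given a formula, consider the tuples $(x_0,y_0,x_1,y_1,\mu)$ for which some instance of it defines a solution joining the two points. They form a subset of the flow that is definable in $\R$. By Proposition \ref{leaf}, these subsets cover the flow in $\KK$. By saturation, finitely many of them cover it.

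(2) Partition $U_\mu$, compatibly with $D_\mu$, into a bounded number of subanalytic $C^1$ cells. We can arrange that both components of $\xi_\mu$ have constant sign on each cell, and that each one-dimensional cell is everywhere transverse or everywhere tangent to $\xi_\mu$.

A periodic orbit separates the plane, and an orbit crossing $D_\mu$ separates $D_\mu$. So such an orbit meets each transverse cell at most once, apart from its endpoints. It meets each tangent cell in at most two pieces. It is therefore a concatenation of a bounded number of graphs over the coordinate axes, each solving one of the two associated families of equations. Now apply (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{main}(2), the union of the limit cycles of $\xi_\mu$ is definable uniformly in $\mu$. Its connected components are the limit cycles. So (1) and (2) follow from cell decomposition.

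The displacement function $\Delta(r)$ on a short transversal to a limit cycle is uniformly definable as well, since the nearby arcs consist of a bounded number of graphs. The multiplicity $\lim_{r\to0}r\Delta'(r)/\Delta(r)$ is thus a definable function with integer values. So it is bounded.

On the sphere, use stereographic projection with the pole as an additional parameter. Every finite set of cycles misses some pole.
\end{proof}

\section{Concluding remarks}\label{remarks}

The programme of \cite{S1} asks for quasianalytic algebras in several variables that are stable under blowings-up. The packets of Section \ref{packets} play this role. Their expansions are indexed by one chain of sectors, and the coefficients are only approximately holomorphic. So we never need to sum a coefficient series on the real axis, where small denominators would prevent it.

The bounds in Corollary \ref{maincor} are not effective, since the proof of Theorem \ref{omin} is by contradiction. Also, Theorem \ref{main} concerns orbits and not their time parametrization. A uniform bound on critical periods would require extending Proposition \ref{models} and Section \ref{flows} to integrals along orbits, which we have not done. Sections \ref{flags}--\ref{elim} make no reference to differential equations, and they apply to any class of functions for which Proposition \ref{models} holds.

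\begin{thebibliography}{99}
\bibitem{ATW} D. Abramovich, M. Temkin and J. W\l odarczyk, Functorial embedded resolution via weighted blowings up, \emph{Algebra Number Theory} 18 (2024).
\bibitem{E} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.
\bibitem{GKS} Z. Galal, T. Kaiser and P. Speissegger, Ilyashenko algebras based on transserial asymptotic expansions, \emph{Adv. Math.} 367 (2020).
\bibitem{Gu} A. Gulkanov, A solution of the Hilbert--Arnold problem, arXiv:2612.11525.
\bibitem{I} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin and P. Speissegger, Transition maps at non-resonant hyperbolic singularities are o-minimal, \emph{J. Reine Angew. Math.} 636 (2009).
\bibitem{LR} J.-M. Lion and J.-P. Rolin, Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles, \emph{Ann. Inst. Fourier} 47 (1997).
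\bibitem{McQ} M. McQuillan, Very functorial, very fast, and very easy resolution of singularities, \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem{M} A. Mourtada, Action de d\'erivations irr\'eductibles sur les alg\`ebres quasi-r\'eguli\`eres d'Hilbert, arXiv:0912.1560.
\bibitem{O} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, github.com/openai/math.
\bibitem{P} A. Parusi\'nski, Lipschitz stratification of subanalytic sets, \emph{Ann. Sci. \'Ecole Norm. Sup.} 27 (1994).
\bibitem{R} R. Roussarie, \emph{Bifurcations of planar vector fields and Hilbert's sixteenth problem}, Birkh\"auser, 1998.
\bibitem{S1} P. Speissegger, Quasianalytic Ilyashenko algebras, \emph{Canad. J. Math.} 70 (2018); arXiv:1606.02751.
\bibitem{S2} P. Speissegger, Limit cycles of planar vector fields: Hilbert's 16th problem and o-minimality, arXiv:1804.03585.
\bibitem{W} A. J. Wilkie, A theorem of the complement and some new o-minimal structures, \emph{Selecta Math.} 5 (1999).
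\bibitem{Y} M. Yeung, Dulac's theorem revisited, \emph{Qual. Theory Dyn. Syst.} 24 (2025).
\end{thebibliography}

\end{document}
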